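\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\sfb}{\mathsf{b}}
\newcommand{\sff}{\mathsf{f}}
\newcommand{\sfk}{\mathsf{k}}
\newcommand{\tp}{{}^{\mathrm t}}
\DeclareMathOperator{\GL}{GL}
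\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\ev}{ev}

\title{A $p$-adic $L$-function on the whole eigenvariety of $U_{n+1}\times U_n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a meromorphic function on the eigenvariety of a definite group $U_{n+1}\times U_n$, for any CM extension and any split prime $p$, which interpolates the ratio of the central Rankin--Selberg value to the adjoint value at $1$. The formula has an explicit factor at $p$ and no $p$-adic period. It holds at every tempered classical point of interlacing weight, with no hypothesis on slope, conductor or multiplicity. At a critical point one has to sum over the sheets of the eigenvariety. The new ingredient is that, along a suitable flag of weights, the branching functional on a Verma module is divisible by the contravariant form.
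\end{abstract}

\tableofcontents

\section{Introduction}

Much of what is known about the arithmetic of central $L$-values comes from deforming them $p$-adically. The natural parameter space for such deformations is an eigenvariety, and Coates and Perrin-Riou \cite{CPR} predict the factor at $p$ that makes interpolation possible. Away from the ordinary locus, constructions in higher rank are usually local. They work near a non-critical point that satisfies a multiplicity one condition, and they involve undetermined $p$-adic periods. We remove these restrictions for definite unitary groups $U_{n+1}\times U_n$.

To be precise, let $E/F$ be a CM extension and $p$ a prime such that all places $v\mid p$ of $F$ split in $E$. Fix an isomorphism $\C\cong\overline\Q_p$. Let $W\subset V$ be totally definite Hermitian spaces of dimensions $n\ge1$ and $n+1$, and embed $H=U(W)$ diagonally in $G=U(V)\times U(W)$. Fix a tame level $K^p=K_SK^S$, hyperspecial outside a finite set $S$, as in \S\ref{notation}. Let $\cE\to\cW$ be the eigenvariety of this level with its weight map. It has dimension $D=(2n+1)[F:\Q]$, and anticyclotomic twisting is among the deformations it parametrises.

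A classical point $x\in\cE$ comes from an automorphic representation $\pi$ of $G$ and a \emph{refinement} $\delta$, that is, a character occurring in the normalised Jacquet module of $\pi_p$. We call $x$ \emph{admissible} if $\pi$ is everywhere tempered and its weight interlaces: at each embedding of $F$,
\begin{equation}\label{interlace}
\lambda_1\ge-\lambda'_n\ge\lambda_2\ge\dots\ge-\lambda'_1\ge\lambda_{n+1}.
\end{equation}
We call $x$ \emph{non-critical} if its generalised eigenspace of overconvergent forms is classical.

We attach three numbers to an admissible point. The first is
\[
\Lambda(\pi)=\frac{\Delta}{|S_\pi|}\cdot\frac{L^{S,p}(1/2,\pi)}{L^{S,p}(1,\pi,\Ad)}.
\]
Here $L(s,\pi)$ is the Rankin--Selberg $L$-function of the base change of $\pi$, archimedean factors are included, $\Delta=\prod_{i=1}^{n+1}L(i,\eta_{E/F}^i)$, and $S_\pi$ is the component group of the parameter of $\pi$.

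The second is $e_p(x)=\prod_{v\mid p}e(\pi_v,\delta_v)$. Write $\delta_v=(\delta_1,\dots,\delta_{n+1};\delta'_1,\dots,\delta'_n)$, and call it \emph{regular} if the $\delta_i$ are distinct and the $\delta'_j$ are distinct. In that case, in terms of Tate's $\gamma$-factors,
\begin{equation}\label{ep}
\begin{split}
e(\pi_v,\delta_v)={}&\prod_j\delta_j(-1)^{j-1}\prod_j\delta'_j(-1)^{j}\,
\prod_{i<j}\gamma(1,\delta_i/\delta_j)\prod_{i<j}\gamma(1,\delta'_i/\delta'_j)\\
&\times\left.\frac{\prod_{i+j>n+1}\gamma(s,\delta_i\delta'_j)}{\prod_{i+j\le n+1}\gamma(s,\delta_i\delta'_j)}\right|_{s=1/2}.
\end{split}
\end{equation}
This has the shape predicted in \cite{CPR}. For irregular $\delta_v$ the factor is a limit of sums of such expressions (Lemma \ref{irregular}).

The third depends on a test function $f\in C_c^\infty(K_S\backslash G_S/K_S)$. It is
\[
J_x(f)=\sum_\pi J_{\pi_S}(f),\qquad J_{\pi_S}(f)=\int_{H_S}\operatorname{tr}\bigl(\pi_S(h)\pi_S(f)\bigr)\,dh,
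\]
where $\pi$ runs over the automorphic representations giving rise to $x$. At most one term is non-zero.

Next we say how to evaluate a meromorphic function $\cL$ at $x$. Choose a neighbourhood $\cU$ of $x$ which is finite over a small polydisc $\Omega\subset\cW$, with $x$ the only point above its weight $\kappa$. For each embedding of $F$ in turn, list the $2n$ successive differences in the chain \eqref{interlace} from left to right, and then its last term. These are analytic functions on $\cW$. Subtracting their values at $\kappa$ gives coordinates $y_1,\dots,y_D$ on $\Omega$. We put
\[
\ev_x(\cL)=\Tr_{\cU/\Omega}(\cL)\big|_{y_1=0}\big|_{y_2=0}\cdots\big|_{y_D=0},
\]
provided that none of these restrictions is to a polar divisor. If $\cL$ is holomorphic at $x$ and the weight map is \'etale there, then $\ev_x(\cL)=\cL(x)$.

\begin{theorem}\label{main}
There is a unique meromorphic function $\cL=\cL_f$ on $\cE$ such that, at every admissible point $x$, the value $\ev_x(\cL)$ is defined and
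\begin{equation}\label{interp}
\ev_x(\cL)=e_p(x)\,\Lambda(\pi)\,J_x(f).
\end{equation}
It has the following further properties.
\begin{enumerate}
\item[(a)] Let $x$ be admissible and non-critical, with $\delta$ regular. Near $x$, the eigenvariety is a finite union of sections of the weight map, and $\cL$ is holomorphic on each. On one of them its value at $x$ is the right side of \eqref{interp}, and on the others it is $0$.
\item[(b)] Let $\cU\to\Omega$ be a local piece of $\cE$ and $a\in\cO(\cU)$. The poles of $\Tr_{\cU/\Omega}(a\cL)$ are simple and lie on the hypersurfaces $\langle d\kappa+\rho,\alpha^\vee\rangle=k$, with $\alpha$ a positive root and $k\in\Z_{\ge1}$. Away from these hypersurfaces, $\cL$ is holomorphic wherever the weight map is \'etale.
\item[(c)] Given a compact open subgroup $K_S^0\subset G_S$, one can choose $K_S\subset K_S^0$ and $f$ so that $J_x(f)=1$ whenever $x$ is admissible and comes from a $\pi$ with $\pi_S^{K_S^0}\ne0$ and $\Hom_{H_S}(\pi_S,\C)\ne0$.
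\end{enumerate}
\end{theorem}

The trace cannot be omitted from \eqref{interp}. Indeed, $\cL$ is already determined by its values at non-critical points where the weight map is \'etale. If it is holomorphic at a point $x$ where the weight map has degree $e$, then $\ev_x(\cL)=e\cL(x)$. So the formula with $\cL(x)$ in place of $\ev_x(\cL)$ fails whenever $e>1$ and the right side is non-zero.

The function $\cL$ is built from a square root which has no poles. Let $\Gamma$ be the anticyclotomic class group of \S\ref{dist}, let $U$ be the compact Hecke operator at $p$, and let $[\ ,\ ]$ be the symmetric Petersson form of \S\ref{kernel}.

\begin{theorem}\label{sqrt}
Let $\cM$ be the module of overconvergent forms of slope $\le h$ over a slope-adapted affinoid $\Omega\subset\cW$. There is an $\cM$-valued distribution $\Theta$ on $\Gamma$, with $|\Theta|_\beta=O(\|U^{-\beta}\|)$, that has the following property. Let $x$ be a classical point of weight $\kappa\in\Omega$ and slope $\le h$, with $\pi$ tempered and $\delta$ regular, and let $\phi\in\pi$ be a corresponding eigenform. Let $\chi$ be an algebraic Hecke character of $\Gamma$, of any conductor at $p$, such that the weight of $\pi\otimes\chi$ interlaces. Then $\Theta_\kappa(\chi)$ is classical and
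\[
[\Theta_\kappa(\chi),\phi]^2=e_p(x\otimes\chi)\,\Lambda(\pi\otimes\chi)\int_{H_S}[g\phi,\phi]\,\chi(\det g)\,dg .
\]
\end{theorem}

Elements of the dual $\cM^*$ are families of distribution-valued forms. Pairing $\Theta$ with an eigenfamily of eigenvalue $a_p$ and constant slope gives an $\cO(\Omega)$-valued distribution of growth $v_p(a_p)$.

The closest earlier result is due to Dimitrakopoulou \cite{Dim}. For $F=\Q$ she constructs such a distribution, up to scalars, near an Iwahori-spherical point of non-critical slope. She assumes that the space of fixed vectors is a line spanned by a test vector, and she interpolates at ramified characters. The ordinary case is treated by Y.~Liu \cite{Liu1} and Liu--Sun \cite{LS} for a fixed representation, the latter with the explicit factor at $p$, and by Hsieh--Yamana \cite{HY} for Hida families on $U_3\times U_2$. Y.~Liu \cite{Liu2} interpolates the period over the ordinary eigenvariety. For Hida families on $\GL_2\times\mathrm{GU}(1)$, Disegni \cite{Dis} obtains an exact formula free of test vectors. Critical points were first treated by Bella\"iche \cite{Bel1} for the cyclotomic $p$-adic $L$-function of a modular form; see also \cite{BB}. We know of no earlier interpolation formula at critical points for $U_{n+1}\times U_n$ with $n\ge2$.

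Our construction of $\Theta$ uses the open $H$-orbit on the flag variety, following \cite{Loe,Roc,BDGJW,Dim}. To square $\Theta$ we invert a symmetric map $\cK:\cM^*\to\cM$, which is an analogue of the pairing of Kim and Bella\"iche on the eigencurve \cite{Bel2}. The difficulty is that $\cK$ degenerates at critical points. We show in Sections \ref{branching} and \ref{families} that the equation $\cK\Psi=\Theta$ nevertheless has a solution without a pole at each step of the flag that defines $\ev_x$. Section \ref{ggp} computes the local factors, and Section \ref{plf} proves the theorems. The use of test functions in place of test vectors is as in \cite{DZ}.

We do not treat non-split primes. We show that $\cL$ is not identically zero when $f$ is the unit (Corollary \ref{nonzero}), but we do not prove that it is non-zero on a prescribed component of $\cE$.

\section{Preliminaries}

\subsection{Notation}\label{notation}

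Write $\A$ for the adeles of $F$, and put $F_p=F\otimes\Q_p$ and $\cO_p=\cO_F\otimes\Z_p$. Choose an orthogonal basis of $V$ whose first $n$ vectors span $W$. By weak approximation we may assume that their Hermitian norms $d_i$ are squares in $F_p$. Conjugation of matrix entries is an involution $c$ of $G$ that preserves $H$. Choosing a place of $E$ above each $v\mid p$ and conjugating by $\diag(\sqrt{d_i})$, we obtain
\[
G(F_p)=\GL_{n+1}(F_p)\times\GL_n(F_p),\qquad H(F_p)=\{(\diag(h,1),h)\},\qquad c(g)=\tp g^{-1}.
\]
Both $G(F_p)$ and the compact group $G_\infty$ lie in $\prod_\tau(\GL_{n+1}\times\GL_n)(\overline\Q_p)$, where $\tau$ runs over the embeddings of $F$. On $G$, the symbol $\det$ means the determinant of the second factor.

The set $S$ consists of finite places prime to $p$. It contains those which ramify in $E$ or at which some $d_i$ is not a unit. The group $K^S$ is the stabiliser of the lattices spanned by our basis, and $K_S$ is $c$-stable. Every tame level contains one of this form.

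Let $B=TN$ and $\bar B=T\bar N$ be the upper and lower triangular Borel subgroups, $\delta_B$ the modulus character, and $\rho$ the half-sum of the positive roots. A subscript $m\ge1$ on a group denotes its principal congruence subgroup modulo $p^m$, and $T_0=T(\cO_p)$. For $r\ge2$ put
\[
I=\bar N_rT_0N_r,\qquad t=\bigl(\diag(p^n,\dots,p,1),\diag(p^n,\dots,p)\bigr).
\]
Global measures are Tamagawa measures, factored so that $G_\infty$ and $H_\infty$ have volume $1$. The sign $\doteq$ means equality up to a non-zero constant that depends only on $V,W,p,K^p$ and the measures. In particular, the constant never depends on $r$, on a weight, or on a representation. We work over a finite extension of $\Q_p$, which we enlarge when needed.

\subsection{Hecke Algebra}\label{hecke}

Let $T^+$ be the monoid of $a\in T(F_p)$ with $aN_ra^{-1}\subset N_r$. It acts on $N_r$-invariant vectors by $U_a=\sum_{n\in N_r/aN_ra^{-1}}na$, and we put $U=U_t$. Let $\cH$ be the commutative algebra generated by the $U_a$ and the spherical Hecke algebras outside $S$ and $p$.

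Let $\epsilon$ be a character of $T_0/T_r$, viewed as a character of $I$. By Casselman's canonical lifting, the part of $\pi_p^{I,\epsilon}$ on which $U$ is invertible is the $\epsilon$-part of the Jacquet module. The refinement $\delta$ corresponds to the eigenvalues $U_a\mapsto(\delta\delta_B^{-1/2})(a)$.

As in the proof of the Gan--Gross--Prasad conjecture, we use the endoscopic classification \cite{Mok,KMSW}. Together with \cite{Car,BP1,MVW} it gives the following facts.
\begin{itemize}
\item If $\pi$ has regular weight, then it is everywhere tempered.
\item If $\pi$ is tempered, then the automorphic representations nearly equivalent to it are tempered, occur with multiplicity one, and have the same local parameters. At most one of them has a non-zero $H_v$-invariant functional for every $v$.
\item We have $\pi\circ c\cong\pi^\vee$. Hence, for tempered $\pi$, the map $\phi\mapsto\phi\circ c$ takes $\pi$ onto $\bar\pi$.
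\end{itemize}

\subsection{Branching Laws}

Let $w_m$ be the antidiagonal permutation matrix of size $m$, and put
\[
\xi=(\xi_1,w_n),\qquad \xi_1=1+\sum_{i=1}^nE_{n+1,i}.
\]

\begin{lemma}\label{open}
The map $H\times B\to G$, $(h,b)\mapsto h\xi b$, is an open immersion of schemes over $\Z$, where $G$ and $H$ denote the split models.
\end{lemma}

\begin{proof}
Suppose that $\xi^{-1}h\xi\in B$, over any ring. The second factor forces $h$ to be lower triangular. The first forces it to be upper triangular and to fix the row $(1,\dots,1)$. So $h=1$. As $\dim H+\dim B=\dim G$, the map is an \'etale monomorphism.
\end{proof}

In particular, for $\bar n\in\bar N$ near $1$ we have
\begin{equation}\label{factor}
\xi\bar n=h(\bar n)\,\xi\,b(\bar n),\qquad h(1)=b(1)=1,
\end{equation}
where $h(\bar n)$ and $b(\bar n)$ are power series with integer coefficients in the entries of $\bar n-1$.

From now on $\lambda$ denotes the whole weight of $G$. Let $V_\lambda$ be the irreducible representation with highest weight vector $v_\lambda$. It carries the contravariant form, with $(gu,u')=(u,\tp gu')$ and $(v_\lambda,v_\lambda)=1$. By the classical branching law, $V_\lambda^H$ is a line when $\lambda$ interlaces. Since $H\xi B$ is dense, this line contains a unique vector $\sfb_\lambda$ with $(\sfb_\lambda,\xi v_\lambda)=1$.

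\begin{lemma}\label{arch}
If $\pi_\infty=V_\lambda$ and $\lambda$ interlaces, then
\[
\frac{(\sfb_\lambda,\sfb_\lambda)}{\dim V_\lambda}\doteq\frac{L_\infty(1/2,\pi)}{L_\infty(1,\pi,\Ad)}.
\]
\end{lemma}

\begin{proof}
We may fix $\tau$. Write $V_\lambda=V_1\otimes V_2$ and $v_\lambda=v_1\otimes v_2$. Let $\eta_j=-\lambda'_{n+1-j}$ be the highest weight of $V_2^\vee$, and put $m_i=\lambda_i-i$ and $l_j=\eta_j-j$. Let $v_\eta\in V_1$ be a unit vector which is highest of weight $\eta$ for $\GL_n$, and let $Q=(\xi_1v_1,v_\eta)^2$. The projection of $\xi v_\lambda$ to $V_\lambda^H$ has squared length $Q/\dim V_2$. So the left side is $1/(Q\dim V_1)$.

Since $\xi_1=\prod_i\exp E_{n+1,i}$, we have
\[
(\xi_1v_1,v_\eta)=\Bigl(v_1,\ \prod_{i=1}^n\frac{E_{i,n+1}^{m_i-l_i}}{(m_i-l_i)!}\,v_\eta\Bigr).
\]
Apply these commuting operators in the order $i=1,\dots,n$. If $l_j=m_j$ for all $j<i$, then $E_{i,n+1}v_\eta$ is a multiple of $v_{\eta+e_i}$. By the Gelfand--Tsetlin formulas \cite[\S2]{Mol}, the square of the multiple is $-\prod_{j\ge i}(l_i-m_j)/\prod_{j>i}(l_i+1-l_j)$. Multiplying gives the classical formula
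\[
Q=\frac{\prod_{i<j}(m_i-m_j-1)!\ \prod_{i<j}(l_i-l_j)!}{\prod_{i\le j}(m_i-l_j)!\ \prod_{i<j}(l_i-m_j-1)!}.
\]
Also $\dim V_1\doteq\prod_{i<j}(m_i-m_j)$. Writing $\lambda+\rho=(k_i;k'_j)$, we obtain
\[
\frac1{Q\dim V_1}\doteq\frac{\prod_{i,j}\Gamma(\frac12+|k_i+k'_j|)}{\prod_{\alpha>0}\Gamma(1+\langle\lambda+\rho,\alpha^\vee\rangle)}.
\]
This is the ratio of $L$-factors up to a constant and a power of $2\pi$. That power is also constant, because interlacing gives $\sum_{i,j}|k_i+k'_j|=\sum_{\alpha>0}\langle\lambda+\rho,\alpha^\vee\rangle$.
\end{proof}

\subsection{Weights and Distributions}\label{dist}

The space $\cW$ parametrises continuous characters $\kappa$ of $T_0$. The derivative $\nu=d\kappa$ gives \'etale coordinates on it. Let $\cW_r$ be the affinoid where $|\nu|\le|p|^{2-r}$ and $\kappa=\exp\langle\nu,\log(\cdot)\rangle$ on $T_r$. It is finite \'etale over a polydisc, and the $\cW_r$ exhaust $\cW$. A classical weight in $\cW_r$ has the form $\lambda\epsilon$, with $\lambda$ dominant and $\epsilon$ a character of $T_0/T_r$.

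Let $\Gamma=U_1(F)\backslash U_1(\A_f)/\det K^p$. The map $\cO_p^\times\to\Gamma$ has finite kernel and open image. We identify an automorphic character $\chi$ of $U_1$ that is trivial on $\det K^p$ and has $\chi_\infty(z)=z^j$, where $j=(j_\tau)$, with the character $z\mapsto\chi(z)z_p^j$ of $\Gamma$. If a function $\varphi$ on $\Gamma$ is analytic on the cosets of $1+p^{r+\beta}\cO_p$, we write $|\varphi|_\beta$ for its Gauss norm, and we use the same symbol for the dual norm on distributions. A distribution $\mu$ has growth $h$ if $|\mu|_\beta=O(p^{h\beta})$.

\section{\texorpdfstring{$p$}{p}-adic Interpolation of Branching Laws}\label{branching}

\subsection{Verma Modules}

Let $\mathfrak g=\bigoplus_\tau(\mathfrak{gl}_{n+1}\oplus\mathfrak{gl}_n)$. For a weight $\nu$ with values in a $\Q$-algebra, let $M(\nu)$ be the Verma module generated by $v_\nu$, and let $M_d$ be its weight space of weight $\nu-d$. The contravariant form gives symmetric maps $S_d:M_d\to M_d^*$.

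By Lemma \ref{open}, $\mathfrak g=\xi^{-1}\mathfrak h\xi\oplus\mathfrak b$. So there is a unique functional $\ell_\nu$ on $M(\nu)$ which kills $\xi^{-1}\mathfrak h\xi\cdot M(\nu)$ and has $\ell_\nu(v_\nu)=1$. Its restriction $\ell_d\in M_d^*$ is polynomial in $\nu$. If $\lambda$ interlaces, then $\ell_\lambda$ factors through $V_\lambda$, where it is $u\mapsto(\sfb_\lambda,\xi u)$.

We recall Jantzen's determinant formula \cite{Jan}. Let $\fl$ be a standard Levi subalgebra with Weyl group $W_\fl$, and suppose that $\nu$ is dominant integral for $\fl$. Put
\[
\mathrm X_\fl(\mu)=\sum_{w\in W_\fl}\operatorname{sgn}(w)\operatorname{ch}M(w\cdot\mu).
\]
The parabolic Verma module $M_\fl(\nu)$ has character $\mathrm X_\fl(\nu)$. Up to a non-zero rational number, the determinant of the contravariant form on its weight space $M_{\fl,d}$ is
\begin{equation}\label{jantzen}
\prod_{\alpha>0,\ \alpha\notin\fl}\ \prod_{k\ge1}\bigl(\langle\nu+\rho,\alpha^\vee\rangle-k\bigr)^{\mathrm X_\fl(\nu-k\alpha)_{\nu-d}},
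\end{equation}
where the subscript denotes the multiplicity of a weight.

\subsection{The Divisibility Theorem}

Let $\Omega$ be a small polydisc around a classical weight $\lambda\epsilon$ with $\lambda$ interlacing. In the coordinates of the introduction, put $\Omega_m=\{y_1=\dots=y_m=0\}$. For $0\le m<D$, let $R_m$ be the localisation of $\cO(\Omega_m)$ at the prime $(y_{m+1})$. It is a discrete valuation ring whose residue field is $\Frac\cO(\Omega_{m+1})$.

\begin{theorem}\label{divis}
Over $R_m$, the functional $\ell_d$ lies in the image of $S_d$ for every $d$.
\end{theorem}

\begin{proof}
Let $\fl$ (resp.\ $\fl'$) be the Levi subalgebra whose roots are the $\alpha$ with $\langle\nu,\alpha^\vee\rangle$ constant on $\Omega_m$ (resp.\ $\Omega_{m+1}$). We fix the differences in \eqref{interlace} from left to right. Hence both are standard, and either $\fl'=\fl$ or $\fl'$ is obtained by enlarging one block $\mathfrak{gl}_a\oplus\mathfrak{gl}_1$ to $\mathfrak{gl}_{a+1}$.

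We first check that $\ell_\nu$ factors through $M_\fl(\nu)$ on $\Omega_m$. The kernel of $M(\nu)\to M_\fl(\nu)$ is generated by the vectors $E_{-\alpha}^{\langle\lambda,\alpha^\vee\rangle+1}v_\nu$, with $\alpha$ a simple root of $\fl$. They are $\mathfrak b$-eigenvectors, and $\mathfrak g=\xi^{-1}\mathfrak h\xi\oplus\mathfrak b$, so it is enough that $\ell_\nu$ kills them. This is a polynomial identity on the affine space $y_1=\dots=y_m=0$. It holds at the interlacing integral points, which are Zariski dense. In the same way, $\ell_\nu$ factors through $M_{\fl'}(\nu)$ on $\Omega_{m+1}$.

Let $\Sigma$ be the set of positive roots of $\fl'$ not in $\fl$. The factors in \eqref{jantzen} are units of $R_m$, except for those with $\alpha\in\Sigma$ and $k=\langle\lambda+\rho,\alpha^\vee\rangle$. Each of these equals $y_{m+1}$. So the determinant has valuation
\[
\sum_{\alpha\in\Sigma}\mathrm X_\fl(s_\alpha\cdot\nu)_{\nu-d},
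\]
computed on $\Omega_{m+1}$. The identity and the reflections $s_\alpha$, $\alpha\in\Sigma$, represent the cosets $W_\fl\backslash W_{\fl'}$. Therefore $\mathrm X_{\fl'}(\nu)=\mathrm X_\fl(\nu)-\sum_{\alpha\in\Sigma}\mathrm X_\fl(s_\alpha\cdot\nu)$, and the valuation equals $\dim M_{\fl,d}-\dim M_{\fl',d}$.

Modulo $y_{m+1}$, the radical of the form contains the kernel of $M_{\fl,d}\to M_{\fl',d}$, which has exactly this dimension. The corank is at most the valuation of the determinant. It follows that the radical equals this kernel, and that every elementary divisor of the form on $M_{\fl,d}$ is $1$ or $y_{m+1}$. The image of such a form consists of the functionals that kill the radical modulo $y_{m+1}$. We saw that $\ell_d$ is one of them. Lifting a preimage from $M_{\fl,d}$ to $M_d$ finishes the proof.
\end{proof}

\begin{lemma}\label{simple}
Let $\Omega\subset\cW$ be a connected open affinoid, and let $R$ be the localisation of $\cO(\Omega)$ at a prime $\mathfrak p$ of height one. If $\mathfrak p$ contains no $\langle\nu+\rho,\alpha^\vee\rangle-k$ with $\alpha>0$ and $k\ge1$, then every $S_d$ is invertible over $R$. Otherwise $\mathfrak p$ kills the cokernel of every $S_d$ over $R$.
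\end{lemma}

\begin{proof}
Use \eqref{jantzen} with $\fl$ the Cartan subalgebra. The prime $\mathfrak p$ contains at most one of the linear factors, and that factor is then a uniformiser. The determinant has valuation $\dim M_{d-k\alpha}$. Modulo $\mathfrak p$, the radical contains the Verma submodule $M(\nu-k\alpha)$, so the corank is at least this valuation. Conclude as above.
\end{proof}

\subsection{Analytic Functions}\label{analytic}

Let $A$ be an affinoid algebra over $\cW_r$, with character $\kappa:T_0\to A^\times$. Let $\cA$ be the module of functions $\sigma:I\to A$ with the following two properties. First, $\sigma(ib)=\kappa(b)\sigma(i)$ for $b\in T_0N_r$. Second, on $\bar N_r$ the function $\sigma$ is a power series in the $\tau(\bar n_{ij})/p^r$ whose coefficients tend to $0$. Left translation by $I$ preserves $\cA$ and its Gauss norm.

Differentiation at $1$ identifies the polynomials of weight $d$ on $\bar N$ with $M_d^*$. Thus each $\sigma\in\cA$ is a convergent sum of components in the spaces $M_d^*$. We need two functions.
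\begin{itemize}
\item Define $\sigma_0\in\cA$ by $\sigma_0(\bar n)=\kappa(b(\bar n))$, with $b$ as in \eqref{factor}. It is left invariant under $I\cap\xi^{-1}H\xi$, so its components are the $\ell_d$.
\item Define $\sfk(\bar nan)=\kappa(a)$ on $I=\bar N_rT_0N_r$. Then $\sfk(\tp i)=\sfk(i)$, and $\sfk(\tp\bar n'\bar n)$ is analytic in $(\bar n',\bar n)$. By its equivariance on both sides, its expansion is $\sum_dS_d$, with $S_d\in M_d^*\otimes M_d^*$.
\end{itemize}

\section{Coleman Families}\label{families}

\subsection{The Eigenvariety}\label{eigen}

Let $\cS$ be the Banach $A$-module of functions $\phi$ on $G(F)\backslash G(\A_f)/K^p$ such that $i\mapsto\phi(gi)$ lies in $\cA$ for every $g$. These are the overconvergent forms. The module $\cS$ is spanned by the Poincar\'e series
\[
P_g(\sigma)(g')=\sum_{\gamma\in G(F)}(\mathbf 1_{K^p}\otimes\sigma)(g^{-1}\gamma g'),\qquad g\in G(\A_f),\ \sigma\in\cA.
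\]
Here $\sigma$ is extended by zero, and the sum is finite.

Let $\kappa=\lambda\epsilon$ be classical. Consider automorphic forms $\phi$ that are fixed by $K^p$, transform under $I$ by $\epsilon$, and are highest weight vectors of weight $\lambda$ at infinity. Write $u\mapsto\phi_u$ for the $G_\infty$-equivariant map on $V_\lambda$ with $\phi_{v_\lambda}=\phi$. We identify $\phi$ with the element $g\mapsto\phi_{g_pv_\lambda}(g)$ of $\cS_\kappa$, and we call such elements classical. This identification multiplies $U_a$ by $\lambda(a)$.

We recall the standard facts \cite{Che1,Che2,Buz}, \cite[Chapter 7]{BC}. The operator $U$ is compact. Over $\cW_r$, the eigenvariety is glued from \emph{local pieces} $\cU\to\Omega$. Here $\Omega$ is a connected open affinoid over which the finite projective summand $\cM=\cS^{\le h}$ is defined, and $\cO(\cU)$ is the image of $\cH\otimes\cO(\Omega)$ in $\operatorname{End}\cM$.

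If $\lambda$ is far enough from the walls in terms of $h$, then every form of slope $\le h$ is classical. Its refinement is then regular, as one sees from valuations, so $\cH$ acts semisimply in such weights. Hence $\cE$ is reduced. Call a point \emph{good} if it is of this kind and $\lambda$ interlaces. Good points are admissible. The interlacing cone has non-empty interior, so good points accumulate at every point of locally algebraic weight. They are therefore Zariski dense in each irreducible component of $\cE|_{\cW_r}$.

\subsection{The Kernel}\label{kernel}

On classical forms of weight $\lambda\epsilon$, and on their translates by $G(\A_f)$, put
\[
\langle\phi,\phi'\rangle=\int_{G(F)\backslash G(\A)}\phi(g)\,\phi'(c(g))\,dg,\qquad
[\phi,\phi']=\frac{\dim V_\lambda}{\vol(K^pI)}\,\langle\phi,\phi'\rangle .
\]
Both forms are symmetric and bilinear. Over any $A$, define $\cK\in\cS\,\widehat\otimes_A\,\cS$ by
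\[
\cK(g,g')=P_{c(g)}(\sfk)(g')=\sum_{\gamma\in G(F)}(\mathbf 1_{K^p}\otimes\sfk)\bigl(c(g)^{-1}\gamma g'\bigr).
\]
We view it as a map from the continuous dual $\cS^*$ to $\cS$.

\begin{proposition}\label{K}
The map $\cK$ is symmetric and $\cH$-equivariant, and its image is stable under the Hecke algebra at $S$. In a classical weight, $\cK\Phi$ is classical for every $\Phi\in\cS^*$, and $[\cK\Phi,\phi]=\Phi(\phi)$ for every classical $\phi$.
\end{proposition}

\begin{proof}
The anti-involution $g\mapsto c(g)^{-1}$ preserves $G(F)$, $K^p$, $\sfk$ and every spherical double coset. This gives symmetry, and equivariance away from $S$ and $p$. Applying $U_a$ in either variable replaces $\sfk$ by the function $\bar na^{-1}a_0n\mapsto\kappa(a_0)$ supported on $\bar N_ra^{-1}T_0N_r$. Applying $f$ in one variable is the same as applying $g\mapsto f(c(g)^{-1})$ in the other.

In weight $\lambda\epsilon$ we have $\sfk(i)=\epsilon(i)(iv_\lambda,v_\lambda)$. So $\cK$ is classical in both variables. Up to $c$, it is the automorphic kernel of the test function $\mathbf 1_{K^p}\otimes\epsilon\mathbf 1_I\otimes(g_\infty v_\lambda,v_\lambda)$. Unfolding and Schur orthogonality on $G_\infty$ give $[\cK(g,\cdot),\phi]=\phi(g)$. Thus $\cK=\sum_i\phi_i\otimes\phi_i^*$ for dual bases of the space of classical forms.
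\end{proof}

We regard $\cM^*$ as the module of functionals on $\cS$ that vanish on the part of slope $>h$. Then $\cK$ restricts to a map $\cM^*\to\cM$.

\subsection{The Period Distribution}

Let $\varphi$ be a function on $\Gamma$ that is analytic on the cosets of $1+p^{r+\beta}\cO_p$. Using Lemma \ref{open}, define a function on $G(\A_f)$ by
\[
\vartheta_\beta(h\,\xi t^{-\beta}\,b\,k)=\varphi(\det h^{-1})\,\kappa(b),\qquad h\in H(\A_f),\ b\in T_0N_r,\ k\in K^p,
\]
and by $0$ elsewhere. Here $\xi$ and $t$ are placed at $p$. Put
\[
\Theta_\beta(\varphi)(g)=\sum_{\gamma\in H(F)\backslash G(F)}\vartheta_\beta(\gamma g).
\]
The sum is finite because $H(F)\backslash H(\A_f)$ is compact.

Apply \eqref{factor} to $t^{-\beta}\bar nt^\beta\in\bar N_{r+\beta}$. It shows that the support of $\vartheta_\beta$ is stable under $I$, and that $\Theta_\beta(\varphi)$ lies in $\cS$ and has norm at most $|\varphi|_\beta$. Next, $t^{-\beta-1}T_0N_r$ is the disjoint union of the sets $t^{-\beta}T_0N_rt^{-1}n^{-1}$ with $n\in N_r/tN_rt^{-1}$. So $U\Theta_\beta(\varphi)=\Theta_{\beta+1}(\varphi)$. Therefore
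\begin{equation}\label{theta}
\Theta(\varphi)=U^{-\beta}\,\Theta_\beta(\varphi)^{\le h}\in\cM
\end{equation}
is independent of $\beta$. It defines a distribution with $|\Theta|_\beta=O(\|U^{-\beta}\|)$. We also write $\Theta$ for the element $\Theta(1)\in\cM$.

Put $K_H=H(\A_f)\cap\xi K^pI\xi^{-1}$. Its component at $p$ is $H_r$, by Lemma \ref{open}.

\begin{proposition}\label{unfold}
Let $\kappa=\lambda\epsilon$ be classical. Let $\chi$ have infinity type $j$ and conductor at $p$ dividing $p^{r+\beta}$. Assume that the weight $\lambda+j$ of $V_\lambda\otimes\det^j$ interlaces. Then $\Theta_\beta(\chi)$ is classical, and for classical $\phi$,
\[
[\Theta_\beta(\chi),\phi]=\frac{\lambda(t^\beta)}{\delta_B(t^\beta)\vol(K_H)}\int_{H(F)\backslash H(\A)}\phi_\sfb\bigl(h\,c(\xi)t^\beta\bigr)\,\chi(\det h)\,dh .
\]
Here $\sfb=\pm\sfb_{\lambda+j}$ is viewed in $V_\lambda$ and normalised by $(\sfb,\xi v_\lambda)=1$.
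\end{proposition}

\begin{proof}
For $g=h\xi t^{-\beta}bk$ we have $\vartheta_\beta(g)=\lambda(t^\beta)\chi(\det h)^{-1}\epsilon(b)\,(\sfb,g_pv_\lambda)$, where $\chi$ now denotes the automorphic character. The factor $\chi(\det h)^{-1}\epsilon(b)$ transforms under $I$ by $\epsilon$, by \eqref{factor}. So $\Theta_\beta(\chi)$ is classical: it is the Poincar\'e series obtained on replacing $g_p$ by $g_\infty$ in the last factor.

Unfold its pairing with $\phi$ to an integral over $H(\A)\backslash G(\A)$. At infinity, Schur orthogonality gives
\[
\int_{G_\infty}(\sfb,gv_\lambda)\,c(g)v_\lambda\,dg=\frac{\sfb}{\dim V_\lambda}.
\]
At the finite places the integrand is constant on its support. The invariant measure on $H\backslash H\xi B$ is a right Haar measure on $B$. Hence the support has volume $\delta_B(t^\beta)^{-1}\vol(K^pI)/\vol(K_H)$. Finally, substitute $c(h)$ for $h$ and use $c(\xi t^{-\beta})=c(\xi)t^\beta$.
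\end{proof}

The next statement carries the results of Section \ref{branching} over to overconvergent forms.

\begin{proposition}\label{transfer}
Let $A$ be a regular affinoid domain over $\cW_r$, over which $\cM$ is defined.
\begin{enumerate}
\item[(i)] If every $S_d$ is injective over $A$, then so is $\cK:\cM^*\to\cM$.
\item[(ii)] Let $R$ be the localisation of $A$ at a prime of height one, and let $q\in A$. If $q\ell_d$ lies in the image of $S_d$ over $R$ for every $d$, then $q\Theta\in\cK(\cM^*\otimes R)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\Phi\in\cM^*$ and $g\in G(\A_f)$. The restriction of $\Phi\circ P_g$ to $M_d^*\subset\cA$ is an element $m_{g,d}\in M_d$. We have
\[
(\cK\Phi)(c(g)\bar n)=(\Phi\circ P_g)\bigl(\sfk(\tp\bar n\,\cdot\,)\bigr).
\]
By \S\ref{analytic}, the component of weight $d$ of this function of $\bar n$ is $S_d(m_{g,d})$. Under the hypothesis of (i), $\cK\Phi=0$ forces all $m_{g,d}$ to vanish. Then $\Phi$ kills all Poincar\'e series, so $\Phi=0$.

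For (ii), let $\varpi\in A$ be a uniformiser of $R$. Since $\cK$ is symmetric, the theory of elementary divisors reduces us to the implication
\[
\cK\Phi\in\varpi^i(\cM\otimes R)\quad\Longrightarrow\quad q\,\Phi(\Theta)\in\varpi^iR
\]
for all $i\ge0$ and $\Phi\in\cM^*\otimes R$. Multiplying $\Phi$ by a unit of $R$, we may assume that $\Phi\in\cM^*$ and $\cK\Phi\in\varpi^i\cM$. Then every $S_d(m_{g,d})$ is divisible by $\varpi^i$. By the hypothesis and the symmetry of $S_d$, each $q\ell_d(m_{g,d})$ lies in $A\cap\varpi^iR$. Ideals of an affinoid algebra are closed, so this ideal also contains
\[
q\,\Phi(P_g(\sigma_0))=\sum_dq\,\ell_d(m_{g,d}).
\]
Finally, $\Phi(\Theta)=\Phi(\Theta_0(1))$, and $\Theta_0(1)$ is the finite sum
\[
\sum_{h\in H(F)\backslash H(\A_f)/K_H}\frac{P_{h\xi}(\sigma_0)}{|H(F)\cap hK_Hh^{-1}|}.\qedhere
\]
\end{proof}

\section{The Gan--Gross--Prasad conjecture}\label{ggp}

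Write $\cP(\phi)=\int_{H(F)\backslash H(\A)}\phi(h)\,dh$. Let $\pi$ be everywhere tempered, and let $\phi,\phi'\in\pi$ be fixed by $K^S$. We have $\phi'\circ c\in\bar\pi$ and $\cP(\phi'\circ c)=\cP(\phi')$. So the Ichino--Ikeda formula \cite{BPLZZ}, \cite[Theorem 1.1.6.1]{BPCZ} reads
\begin{equation}\label{II}
\cP(\phi)\cP(\phi')\doteq\Lambda(\pi)\,\frac{L_\infty(1,\pi,\Ad)}{L_\infty(1/2,\pi)}\int_{H_S\times H(F_p)\times H_\infty}\langle h\phi,\phi'\rangle\,dh .
\end{equation}

\subsection{Places above \texorpdfstring{$p$}{p}}

Fix $v\mid p$ and drop it from the notation. Let $\psi$ be an unramified additive character of $F_v$, and use it to define the $\gamma$-factors. Let $\pi$ be an irreducible tempered representation of $G(F_v)$. Up to scalars it has a unique non-zero bilinear form with $[gu,c(g)u']=[u,u']$. Put
\[
\alpha(u,u')=\int_H[hu,u']\,dh .
\]
If $\delta$ is a refinement of $\pi$, then $\pi$ embeds in $\Ind_B^G\delta$ and is a quotient of $\Ind_{\bar B}^G\delta$. Let $\sff_\delta\in\Ind_{\bar B}^G\delta$ be supported on $\bar BN_r$ and equal to $1$ on $N_r$, and let $u_\delta$ be its image in $\pi$. Then $U_au_\delta=(\delta\delta_B^{-1/2})(a)u_\delta$.

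\begin{proposition}\label{local}
Suppose that $\delta$ is regular, and trivial on $T_{r+\beta}$ and on $T_r\cap G^{\mathrm{der}}$. Then $[u_\delta,u_\delta]\ne0$ and
\[
\frac{\alpha\bigl(c(\xi)t^\beta u_\delta,\ c(\xi)t^\beta u_\delta\bigr)}{[u_\delta,u_\delta]}\doteq(\delta^2\delta_B)(t^\beta)\,e(\pi,\delta).
\]
The constant is independent of $\beta$.
\end{proposition}

\begin{proof}
Let $\psi_N$ be the standard generic character built from $\psi$ on the first factor and from $\psi^{-1}$ on the second. Since $\pi$ is generic, the Jacquet integral $W_\sff(g)=\int_N\sff(ng)\psi_N^{-1}(n)\,dn$ maps $\Ind_{\bar B}^G\delta$ onto the Whittaker model of $\pi$. Put $w=(w_{n+1},w_n)$ and $\widetilde W(g)=W(w\,c(g))$. By \cite{Ber} we may take $[W,W']=\int_{N\backslash P}W\widetilde W'$, where $P$ is the product of the two mirabolic subgroups.

\emph{The numerator.} Let $Z(s,W)$ be the local Rankin--Selberg integral. By \cite[Proposition 4.10]{Zh2}, $\alpha(W,W)\doteq Z(\frac12,W)Z(\frac12,\widetilde W)$. The functional equation and the multiplicativity of $\gamma$-factors \cite{JPSS} turn this into
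\begin{equation}\label{step1}
\alpha(W,W)\doteq\prod_j\delta'_j(-1)^n\cdot\Bigl(Z(s,W)^2\prod_{i,j}\gamma(s,\delta_i\delta'_j)\Bigr)\Big|_{s=1/2}.
\end{equation}
For unitary $\delta$ and $0<\operatorname{Re}s<1$, Li--Liu--Su--Sun \cite[Theorem 1.6]{LLSS} prove that
\begin{equation}\label{llss}
\int_H\sff(zh)\,|\det h|^{s-1/2}\,dh=\pm\prod_{i+j\le n+1}\gamma(s,\delta_i\delta'_j)\cdot Z(s,W_\sff).
\end{equation}
Their element $z\in G(\Z)$ lies in the open $(\bar B,H)$-double coset in every characteristic \cite[Lemma 1.1]{LLSS}. By Lemma \ref{open}, $z\in\bar B(\Z)\,\tp\xi\,H(\Z)$. So we may replace $z$ by $\tp\xi=c(\xi)^{-1}$, at the cost of a sign.

Take $\sff=c(\xi)t^\beta\sff_\delta$. The integrand is supported where $c(\xi)^{-1}h\,c(\xi)\in\bar B\,t^\beta N_rt^{-\beta}$. By Lemma \ref{open}, this set lies in $H_{r+\beta}$ and has volume $\doteq\delta_B(t^\beta)\vol(N_r)$. On it the integrand equals $(\delta\delta_B^{-1/2})(t^\beta)$. Hence
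\begin{equation}\label{step2}
Z(s,c(\xi)t^\beta W_{\sff_\delta})\doteq\pm(\delta\delta_B^{1/2})(t^\beta)\vol(N_r)\prod_{i+j\le n+1}\gamma(s,\delta_i\delta'_j)^{-1}.
\end{equation}
Expand both sides as Laurent series in $q_v^{-s}$. The coefficients are regular functions of an unramified twist of $\delta$. So \eqref{step2} also holds for non-unitary $\delta$.

\emph{The denominator.} Since $\delta$ is regular, the intertwining operator $\mathsf M\sff(g)=\int_N\sff(ng)\,dn$ is holomorphic at $\delta$ and spans $\Hom_G(\Ind_{\bar B}^G\delta,\Ind_B^G\delta)$. Thus it factors through $\pi$, and
\[
\int_{\bar N}\mathsf M\sff(\bar n)\,\sff'(c(\bar n))\,d\bar n=C(\delta)\,[W_\sff,W_{\sff'}]
\]
for some scalar $C(\delta)$. The function $\sff_\delta$ is fixed by $\bar N_r$, so for $\sff=\sff'=\sff_\delta$ the left side is $\vol(N_r)^2$.

To find $C(\delta)$, replace $\sff$ by $n\sff$ and take the stable integral against $\psi_N^{-1}(n)$. We use the two formulas of Lapid and Mao for this integral, one for induced pairings and one for the mirabolic pairing \cite[\S\S2, 4]{LM}. They give
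\[
\Bigl(\int_N\mathsf M\sff(wn)\,\psi_N^{-1}(n)\,dn\Bigr)\widetilde W_{\sff'}(1)\doteq C(\delta)\,W_\sff(1)\,\widetilde W_{\sff'}(1).
\]
So, up to a constant, $C(\delta)$ is the inverse of Shahidi's local coefficient. This is a product of rank one factors, one for each positive root \cite{Sha}. For $\GL_2$, the identity
\[
\begin{pmatrix}1&y\\0&1\end{pmatrix}w_2=\begin{pmatrix}y&0\\1&-y^{-1}\end{pmatrix}\begin{pmatrix}1&y^{-1}\\0&1\end{pmatrix}
\]
shows that the factor is $\delta_2(-1)\int(\delta_2/\delta_1)(y)\psi(y)\,dy/|y|=\delta_2(-1)\gamma(1,\delta_1/\delta_2)$. With $\psi^{-1}$ in place of $\psi$, it is $\delta_1(-1)\gamma(1,\delta_1/\delta_2)$. Therefore
\begin{equation}\label{step3}
\frac{\vol(N_r)^2}{[u_\delta,u_\delta]}\doteq\prod_{i<j}\delta_j(-1)\gamma(1,\delta_i/\delta_j)\prod_{i<j}\delta'_i(-1)\gamma(1,\delta'_i/\delta'_j).
\end{equation}
Combining \eqref{step1}, \eqref{step2} and \eqref{step3} gives the result. The sign in \eqref{step2} disappears on squaring.
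\end{proof}

Now let $\delta$ be any refinement. Both factors of $\pi$ are induced from unitary twists of Steinberg representations. Twist each of these Steinberg representations by a unitary unramified character in general position. This gives a tempered representation $\pi^\sharp$ all of whose refinements are regular. Let the twists tend to $1$, and set
\[
e(\pi,\delta)=\lim\sum_{\delta^\sharp}e(\pi^\sharp,\delta^\sharp),
\]
where $\delta^\sharp$ runs over the refinements of $\pi^\sharp$ that tend to $\delta$.

\begin{lemma}\label{irregular}
The limit exists, and it agrees with \eqref{ep} if $\delta$ is regular. Suppose that $\epsilon=\delta|_{T_0}$ is trivial on $T_r$, and let $u_i$, $u_i^*$ be dual bases of the generalised $\delta$-eigenspace in $\pi^{I,\epsilon}$. Then, with the constant of Proposition \ref{local},
\[
\sum_i\alpha\bigl(c(\xi)u_i,c(\xi)u_i^*\bigr)\doteq e(\pi,\delta).
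\]
\end{lemma}

\begin{proof}
For regular $\delta$ the eigenspace is spanned by $u_\delta$, and the formula with \eqref{ep} is Proposition \ref{local}. In general the left side is $\int_H\operatorname{tr}\bigl(\pi(\xi^{-1}h\,c(\xi))\,\mathrm{pr}_\delta\bigr)\,dh$, where $\mathrm{pr}_\delta$ is the projector onto the generalised eigenspace. Realise the $\pi^\sharp$ on a fixed space. Then $\sum_{\delta^\sharp}\mathrm{pr}_{\delta^\sharp}$ tends to $\mathrm{pr}_\delta$. The matrix coefficients of the $\pi^\sharp$ are uniformly dominated by Harish-Chandra's function $\Xi$, which is integrable over $H$ \cite{BP1}. The lemma follows by dominated convergence.
\end{proof}

\subsection{Places in \texorpdfstring{$S$}{S}}

The idea of the next result comes from W.~Zhang's truncated local expansion \cite{Zh2}. A different approach to relative characters in families is given in \cite{CF}.

\begin{proposition}\label{tame}
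Let $v\in S$ and let $K_v^0\subset G(F_v)$ be a compact open subgroup. There is $f_v\in C_c^\infty(G(F_v))$ such that $J_{\pi_v}(f_v)=1$ for every irreducible tempered $\pi_v$ with $\pi_v^{K_v^0}\ne0$ and $\Hom_{H_v}(\pi_v,\C)\ne0$.
\end{proposition}

\begin{proof}
Let $k=F_v$ if $v$ splits, and $k=E_v$ otherwise. Choose a non-trivial character $\psi$ of $k$, trivial on $F_v$ in the second case. Let $P\subset\GL_m(k)$ be the mirabolic subgroup and $\cS_P=C_c^\infty(N\backslash P,\psi)$. For each tempered $\Pi$, restriction to $P$ embeds its Whittaker model isometrically in $L^2(N\backslash P,\psi)$, and the image contains $\cS_P$ \cite{Ber}. Fix $0\ne\zeta\in\cS_P$, and let $W_\Pi^\zeta$ be the Whittaker function restricting to $\zeta$.

Let $\Pi$ run over the tempered members of finitely many Bernstein components. We claim that one open subgroup fixes all $W_\Pi^\zeta$, and that one test function acts on every $\Pi$ as the orthogonal projector onto $\C W_\Pi^\zeta$.

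The representation $\cS_P$ is irreducible, and it has a unique invariant sesquilinear form up to scalars. Its matrix coefficients have compact support, since it is the restriction of a supercuspidal representation. By Schur's argument, the operator
\[
\mathsf T=\int_P\overline{\langle g\zeta,\zeta\rangle}\,g\,d_lg
\]
on $L^2(N\backslash P,\psi)$ has image $\C\zeta$. Our $\Pi$ form finitely many compact families of induced representations, each realised on a fixed space. Near a given member there is a fixed smooth vector $u$ with $\Pi(\mathsf T)u\ne0$. This vector is a multiple of $W_\Pi^\zeta$, and it is fixed by an open subgroup independent of $\Pi$. By compactness, one compact open subgroup $K'$ fixes all $W_\Pi^\zeta$. A multiple of $\mathbf 1_{K'}*\mathsf T*\mathsf T^**\mathbf 1_{K'}$ is then the required test function. This proves the claim.

We apply it to the base changes $\Pi=\Pi_{n+1}\boxtimes\Pi_n$ of the $\pi_v$, with the characters $\psi$ and $\psi^{-1}$. For split $v$ we take $\Pi=\pi_v$. In each factor, take $\zeta$ equal to $1$ on a small principal congruence subgroup of $P$, and supported on its product with $N$. Choose $\zeta_n$ first. Then choose $\zeta_{n+1}$ so that the $\GL_n$-part of its congruence subgroup fixes all $W_{\Pi_n}^{\zeta_n}$. Let $W$ be the product of the two Whittaker functions, and let $f'$ be the test function that projects onto it. Both $Z(\frac12,W)$ and $\|W\|$ are non-zero and independent of $\Pi$.

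If $v$ splits, \cite[Proposition 4.10]{Zh2} gives $J_{\pi_v}(f')\doteq|Z(\frac12,W)|^2/\|W\|^2$. So a multiple of $f'$ works.

If $v$ does not split, let $\mathsf R(W)$ be the Flicker--Rallis functional. It is the integral of $W$, twisted by a quadratic character, over the $F_v$-points of the two mirabolic subgroups modulo $N$. It too is non-zero and independent of $\Pi$. Hence so is the Jacquet--Rallis relative character
\[
I_\Pi(f')=Z(\tfrac12,W)\,\overline{\mathsf R(W)}/\|W\|^2 .
\]
Let $f_v$ be a smooth transfer of $f'$, which exists by \cite{Zh1}. By \cite[Theorem 4]{BP2}, for distinguished tempered $\pi_v$ the number $J_{\pi_v}(f_v)$ is $I_\Pi(f')$ times a non-zero constant independent of $\pi_v$. So a multiple of $f_v$ works.
\end{proof}

\subsection{Classical Values}

Write $1_x$ for the projector onto the generalised eigenspace of a point $x$.

\begin{proposition}\label{classical}
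There is a constant $C_0\ne0$, independent of $r$, with the following properties.
\begin{enumerate}
\item[(i)] If $x$ is admissible of weight $\kappa\in\cW_r$, then $[1_xf\Theta_\kappa,\Theta_\kappa]=C_0\,e_p(x)\Lambda(\pi)J_x(f)$.
\item[(ii)] The formula of Theorem \ref{sqrt} holds with its right side multiplied by $C_0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\phi,\phi'\in\pi$ be classical forms of slope $\le h$. Since $U$ is self-adjoint, $[\Theta,\phi]=[\Theta_0(1),\phi]$. By Proposition \ref{unfold} this equals $\vol(K_H)^{-1}\cP(c(\xi)\phi_\sfb)$. Now \eqref{II} gives
\[
[\Theta,\phi][\Theta,\phi']\doteq\frac{\vol(K^pI)}{\vol(K_H)^2}\cdot\frac{(\sfb,\sfb)\,L_\infty(1,\pi,\Ad)}{\dim V_\lambda\cdot L_\infty(1/2,\pi)}\cdot\Lambda(\pi)\int_{H_S\times H(F_p)}[h\,c(\xi)\phi,c(\xi)\phi']\,dh .
\]
The first ratio is independent of $r$, because $\dim H=\dim N$. The second is constant by Lemma \ref{arch}.

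Let $\phi_i$, $\phi_i^*$ be dual bases of the classical generalised eigenspace of $x$, adapted to its orthogonal decomposition according to $\pi$. The left side of (i) is $\sum_i[\Theta,f\phi_i][\Theta,\phi_i^*]$. Inserting the formula above and using Lemma \ref{irregular} gives (i).

For (ii), let $\delta\chi$ denote the refinement of $\pi\otimes\chi$, and take $\beta$ large. The $U$-eigenvalue of $\phi$ in $\cS_\kappa$ is $(\lambda\delta\delta_B^{-1/2})(t)$. By \eqref{theta} and Proposition \ref{unfold},
\[
[\Theta(\chi),\phi]=\pm\frac{\cP\bigl(c(\xi)t^\beta(\phi_\sfb\otimes\chi)\bigr)}{(\delta\chi\,\delta_B^{1/2})(t^\beta)\vol(K_H)}.
\]
Square this, and repeat the computation for $\pi\otimes\chi$ using Proposition \ref{local}. The factors involving $t^\beta$ cancel.
\end{proof}

\section{The \texorpdfstring{$p$}{p}-adic \texorpdfstring{$L$}{L}-function}\label{plf}

From now on we replace $\Theta$ by $C_0^{-1/2}\Theta$. Theorem \ref{sqrt} then follows from \eqref{theta} and Propositions \ref{unfold} and \ref{classical}(ii).

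\begin{proof}[Proof of Theorem \ref{main}]
\emph{Construction.} Fix $r$, and let $\cU\to\Omega\subset\cW_r$ be a local piece, with module $\cM$. By \eqref{jantzen} and Proposition \ref{transfer}(i), $\cK$ is invertible over $\Frac\cO(\Omega)$. Since $\cU$ is reduced, the trace form of its total ring of fractions over $\Frac\cO(\Omega)$ is non-degenerate. So there is a unique meromorphic function $\cL$ on $\cU$ with
\begin{equation}\label{def}
\Tr_{\cU/\Omega}(a\cL)=(\cK^{-1}\Theta)(af\Theta)\qquad\text{for all }a\in\cO(\cU).
\end{equation}
This is compatible with shrinking $\Omega$ and with increasing $h$. We obtain a meromorphic function on $\cE|_{\cW_r}$.

\emph{Interpolation.} Let $x$ be a classical point of interlacing weight $\kappa\in\cW_r$. Take $\Omega$ to be a small polydisc around $\kappa$, so that $1_x$ lifts to an idempotent of $\cO(\cU)$. For $0\le m<D$, Theorem \ref{divis} and Proposition \ref{transfer}(ii) give
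\[
\Psi_m\in\cM^*\otimes R_m\qquad\text{with}\qquad\cK\Psi_m=\Theta .
\]
Put $Z_m=\Psi_m(1_xf\Theta)\in R_m$. By \eqref{def}, $Z_0$ is the trace of $\cL$ over the sheets through $x$.

Over any field, the quantity $\Psi(1_xf\Theta)$ is the same for all solutions $\Psi$ of $\cK\Psi=\Theta$. Indeed, if a solution exists, then $1_xf\Theta$ lies in the image of $\cK$ by Proposition \ref{K}. By symmetry it is therefore killed by $\ker\cK$.

The reduction of $\Psi_m$ modulo $y_{m+1}$ is a solution over $\Frac\cO(\Omega_{m+1})$. So $Z_m$ has no pole along $\Omega_{m+1}$, and for $m+1<D$ its restriction is $Z_{m+1}$. At the last step we obtain $\Psi(1_xf\Theta_\kappa)$, where $\Psi$ is a solution in weight $\kappa$. The form $\Theta_\kappa$ is classical by Proposition \ref{unfold}, and hence so is $1_xf\Theta_\kappa$. Proposition \ref{K} now gives
\begin{equation}\label{period}
\ev_x(\cL)=\Psi(1_xf\Theta_\kappa)=[\Theta_\kappa,1_xf\Theta_\kappa].
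\end{equation}
For admissible $x$, this is \eqref{interp} by Proposition \ref{classical}(i).

\emph{Uniqueness and gluing.} Suppose that two meromorphic functions on $\cE|_{\cW_r}$ satisfy \eqref{interp}. They agree at every good point where both are holomorphic and the weight map is \'etale. These points are Zariski dense, so the functions are equal. The right side of \eqref{interp} does not involve $r$. Hence the functions constructed for different $r$ glue to a unique function on $\cE$.

\emph{Proof of (a).} We adapt Chenevier's multiplicity one argument \cite{Che3}. Work over the henselian local ring $\cO_{\cW,\kappa}$. Since $x$ is non-critical and $\delta$ is regular, the fibre of $1_x\cM$ is $\bigoplus_\pi\pi_S^{K_S}$, where $\pi$ runs over the representations giving rise to $x$. By \S\ref{hecke}, the summands are pairwise non-isomorphic simple modules for the Hecke algebra at $S$. So some element of that algebra acts on the fibre with distinct eigenvalues. By Hensel's lemma, $1_x\cM$ is the direct sum of its eigenlines.

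On each line, $\cH$ acts through a character $\theta:\cH\to\cO_{\cW,\kappa}$, which defines a section of the weight map. Near $x$, the eigenvariety is the union of these sections. Let $\cM_\theta$ be the sum of the lines with character $\theta$. It is stable under the Hecke algebra at $S$, so its fibre is a sum of some of the $\pi_S^{K_S}$.

By Proposition \ref{K}, $\cK$ is invertible on the fibre of $1_x\cM$. So it gives isomorphisms $\cM_\theta^*\to\cM_\theta$. By \eqref{def}, the restriction of $\cL$ to the section $\theta$ is $(\cK^{-1}\Theta_\theta)(f\Theta_\theta)$, where $\Theta_\theta$ is the component of $\Theta$ in $\cM_\theta$. This function is holomorphic. Its value at $\kappa$ is the contribution to \eqref{interp} of the $\pi$ that occur in the fibre of $\cM_\theta$. At most one $\pi$ has a non-zero contribution, and (a) follows.

\emph{Proof of (b) and (c).} The statement about poles follows from \eqref{def}, Lemma \ref{simple} and Proposition \ref{transfer}(ii), with $q$ equal to $1$ or to a uniformiser. Where the weight map is \'etale, the trace form is perfect, so holomorphy of all $\Tr(a\cL)$ implies that of $\cL$. For (c), take $f=\bigotimes_{v\in S}f_v$ as in Proposition \ref{tame}, with $\prod_vK_v^0\subset K_S^0$. Then take a $c$-stable $K_S\subset K_S^0$ under which $f$ is bi-invariant.
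\end{proof}

Formula \eqref{period} lets non-vanishing spread from any classical point of interlacing weight, even a critical or non-tempered one.

\begin{corollary}\label{nonzero}
Let $x$ be a classical point of interlacing weight with $\ev_x(\cL_f)\ne0$. Then some irreducible component of $\cE$ through $x$ contains a Zariski dense set of admissible points with $L(1/2,\pi)\ne0$. If $f$ is the unit of the Hecke algebra, this applies to the point given by the trivial representation. In particular, $\cL_f$ is then not identically zero.
\end{corollary}

\begin{proof}
The function $\cL_f$ is non-zero on some component through $x$. Apply \eqref{interp} at the good points of that component where $\cL_f$ is holomorphic and non-zero and the weight map is \'etale. For the trivial representation, weak approximation shows that the classical generalised eigenspace consists of the constants. By \eqref{period}, $\ev_x(\cL_f)=[\Theta,1]^2/[1,1]$. This is non-zero by Proposition \ref{unfold}.
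\end{proof}

\end{document}
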